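\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Ergodic maps and rigidity]{Extremal ergodic maps and the rigidity of nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Antonelli and Young showed that an ergodic quasi-isometry between simply connected nilpotent Lie groups induces an isomorphism of cohomology algebras. We show that, under an explicit algebraic condition on one of the groups, a well-chosen ergodic quasi-isometry produces an isomorphism of the groups themselves. This proves the quasi-isometric classification conjecture for all groups of step at most five with rigid asymptotic cone, for the unitriangular groups, and for other families of unbounded step. It separates groups with the same asymptotic cone and the same cohomology algebra.

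We also construct an ergodic map whose averaged pullback does not preserve Massey products.
\end{abstract}

\maketitle

\section{Introduction}

It is conjectured that a simply connected nilpotent Lie group is determined up to isomorphism by its quasi-isometry class. Most progress on this conjecture has come from invariants. Pansu \cite{Pansu} proved that the associated graded group, which is the asymptotic cone, is one. Shalom \cite{Shalom} added the Betti numbers, and Sauer \cite{Sauer} and Gotfredsen--Kyed \cite{GK} added the real cohomology algebra. Amann \cite{Amann} gave examples of groups determined by these invariants, and Dehn functions also distinguish groups with the same cone \cite{LPT,GLP}.

Antonelli and Young \cite{AY} obtained the isomorphism of cohomology algebras by averaging pullbacks of forms under an \emph{ergodic map}. They observed that the conjecture would follow if this isomorphism respected the higher cohomology operations. More recently, Mukherjee, Samanta, and Thandar \cite{MST} prescribed such an isomorphism in degree one by choosing an extreme point among the averaged derivatives of a quasi-isometry, and Burago \cite{Burago} used their construction to find quasi-isometric lattices that are not bilipschitz equivalent.\footnote{The preprint \cite{Das} announces the conjecture for finitely generated groups, as a consequence of the assertion that integrable measure equivalence determines the Mal'cev completion. That assertion conflicts with the theorem of Delabie, Llosa Isenrich, and Tessera \cite{DLT} that nilpotent groups with isomorphic cones are integrably measure equivalent. We therefore treat the conjecture as open.}

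In this paper, we pass from cohomology algebras to Lie algebras. To state the results, we recall the setting of \cite{AY}. Let $G$ and $H$ be simply connected nilpotent Lie groups with left-invariant Riemannian metrics and Lie algebras $\fg$ and $\fh$. Let $Y_0=Y_0(G,H)$ consist of the smooth maps that preserve the identity and whose differential, written in left-invariant frames, is bounded together with all its left-invariant derivatives. The group $G$ acts on $Y_0$ by $(f\cdot g)(x)=f(g)^{-1}f(gx)$. A map $\psi\in Y_0$ is \emph{ergodic} if the distribution of $\psi\cdot g$, for $g$ uniform in larger and larger balls about the identity, converges to an ergodic measure. Averaging pullbacks over these balls then gives an algebra homomorphism $\overline{\psi^*}\colon H^*(\fh)\to H^*(\fg)$. All cohomology has real coefficients.

We call $f\in Y_0$ a \emph{coarse quotient} if there is an $L$ such that, for all $g\in G$ and $R\ge1$, the ball $B(f(g),R)$ lies in the $L$--neighborhood of $f(B(g,LR))$. Quasi-isometries in $Y_0$ and surjective homomorphisms are examples.

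Let $\fh=\gamma_1\fh\supset\gamma_2\fh\supset\cdots$ be the lower central series and let $\gr\fh$ be the associated graded algebra. We define
\[
m(\fh):=\min\{j:\text{ some nonzero $Y\in\gr\fh\otimes\C$ of degree $j$ has $\operatorname{rank}\ad Y\le1$}\}.
\]
By \cite{DR,OW}, $m(\fh)\ge2$ exactly when the asymptotic cone of $H$ is \emph{rigid}, meaning that its contact vector fields form a finite-dimensional space. The \emph{core} of $\fh$ is the ideal
\begin{equation}\label{eq:core}
\fk:=\bigcap_{\fn}\big(\fn+\gamma_{m(\fh/\fn)}\fh\big)\subset\gamma_{m(\fh)}\fh,
\end{equation}
where $\fn$ ranges over the proper ideals of $\fh$. Our main result is the following.

\begin{thm}\label{thm:maps}
Let $f\in Y_0(G,H)$ be a coarse quotient and let $\fk$ be the core of $\fh$. There are an ergodic map $\psi$ in the closure of $f\cdot G$ and a surjective Lie algebra homomorphism
\[
\Phi\colon\fg\to\fh/[\fk,[\fk,\fk]]
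\]
such that $\overline{\psi^*}$ and $\Phi^*$ agree on all classes pulled back from $H^*(\fh/[\fk,\fk])$.
\end{thm}

In particular, when $\fk$ is abelian, $\overline{\psi^*}$ is induced by a homomorphism $\fg\to\fh$, so it respects all higher operations. For quasi-isometries, we obtain the following theorem.

\begin{thm}\label{thm:qi}
Let $G$ and $H$ be quasi-isometric simply connected nilpotent Lie groups and let $m=m(\fh)$.
\begin{enumerate}
\item The quotients of $\fg$ and $\fh$ by their ideals $[\gamma_m,[\gamma_m,\gamma_m]]$ are isomorphic.
\item If the core of $\fh$ has step at most two, for instance if $H$ has step less than $3m$, then $G$ and $H$ are isomorphic.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:examples}
In each of the following cases, every simply connected nilpotent Lie group quasi-isometric to $H$ is isomorphic to $H$.
\begin{enumerate}
\item The cone of $H$ is rigid and $[H,H]$ has step at most two. The latter condition holds whenever $H$ has step at most five.
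\item $H$ is the group of real unitriangular $n\times n$ matrices.
\item For some $k\ge3$, $H$ has step less than $3k$ and $\fh/\gamma_{k+1}\fh$ is free $k$--step nilpotent on at least two generators.
\item $H$ is a product of such groups and groups of step at most two.
\end{enumerate}
\end{cor}

These results do not follow from the invariance of the cone and the cohomology algebra. For example, define six-dimensional algebras $\fh_0$ and $\fh_1$ by $\ud e^1=\ud e^2=0$ and
\begin{equation}\label{eq:example}
\ud e^3=e^{12},\qquad \ud e^4=e^{13},\qquad \ud e^5=e^{14}+te^{23},\qquad \ud e^6=e^{25}-e^{34},
\end{equation}
where $t=0,1$ and $e^{ij}=e^i\wedge e^j$. In Section~\ref{sec:proof}, we check that the two groups share both invariants and are not quasi-isometric.

We do not prove the full conjecture. The model filiform algebras, for instance, equal their own cores, so Theorem~\ref{thm:qi}(2) does not apply to them in step three or more. The next result shows that ergodicity alone does not control the higher operations.

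\begin{prop}\label{prop:massey}
Let $H$ be the three-dimensional Heisenberg group. There is an ergodic map $\psi\in Y_0(\R^2,H)$ such that $\overline{\psi^*}$ vanishes on $H^1(\fh)$ but not on some triple Massey product of classes in $H^1(\fh)$. Consequently, $\overline{\psi^*}$ is not the linear part of any $C_\infty$--morphism.
\end{prop}

\subsection*{Outline of paper}
After fixing notation in Section~\ref{sec:prelim}, we view the derivative of a random map as a flat $\fh$--valued form. In Section~\ref{sec:flat}, we turn a flat form that is constant modulo a two-step ideal into a homomorphism. It then remains to make the derivative constant modulo the core by a gauge transformation.

At large scales, a Lipschitz map almost satisfies the contact equations of the cone. In Section~\ref{sec:linear}, we show that the linearized equations control the layers of degree less than $m$. To use them, we need the map to be nearly affine on \emph{every} large ball, while the ergodic theorem only gives this on most balls. In Section~\ref{sec:extremal}, we rule out the exceptional balls by maximizing the norm of the averaged derivative. This step needs no regularity theorem for bilipschitz maps of the cone. In Section~\ref{sec:layers}, we build the gauge transformation one layer at a time. We prove the main theorems in Section~\ref{sec:proof} and Proposition~\ref{prop:massey} in Section~\ref{sec:massey}.

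\section{Preliminaries}\label{sec:prelim}

We give $Y_0$ the topology of smooth convergence on compact sets, and we use three facts from \cite[Sections 3 and 7]{AY}. Orbit closures in $Y_0$ are compact and metrizable. If $\mu$ is an ergodic probability measure on a compact invariant set, then $\mu$--almost every point is an ergodic map with limit measure $\mu$. Finally, if $G$ and $H$ are quasi-isometric, then $Y_0$ contains a quasi-isometry. Note also that the orbit closure of a coarse quotient consists of coarse quotients.

Write $\fh=V_1\oplus\dots\oplus V_s$ with $\gamma_i\fh=V_i\oplus\dots\oplus V_s$. We denote the components of $v\in\fh$ by $v_i$, identify $\gr\fh$ with $\bigoplus V_i$, and write $[\cdot,\cdot]_0$ for its bracket.

In order to have dilations, we fix a surjective homomorphism $F\to G$ from a free nilpotent Lie group whose step is at least those of $G$ and $H$. Thus $F$ acts on $Y_0$, and we regard elements of $Y_0$ as maps on $F$. Let $X_1,\dots,X_d$ be free generators of its Lie algebra $\ff$, viewed as left-invariant fields, and let $\nabla w=(X_1w,\dots,X_dw)$. We use the associated Carnot--Carath\'eodory metric, with norm $|g|$, balls $B(g,r)$ and $B_r=B(e,r)$, dilations $\delta_r$, and homogeneous dimension $Q$. Degrees of polynomials and of left-invariant operators are homogeneous degrees, and polynomials of degree at most one are called \emph{affine}. On every ball $B$ of radius $r$ we have the Poincar\'e inequality \cite{Jerison}
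\[
\fint_B\Big|w-\fint_Bw\Big|^2\le Cr^2\fint_B|\nabla w|^2 .
\]

For $\chi\in C_c^\infty(F)$, let $T^\chi_rw(g):=\int\chi(x)w(g\delta_rx)\,\ud x$. If $\tilde X_a$ is the right-invariant field corresponding to $X_a$, then
\begin{equation}\label{eq:parts}
T_r^\chi X_aw=-r^{-1}T_r^{X_a\chi}w,\qquad X_aT_r^\chi w=-r^{-1}T_r^{\tilde X_a\chi}w.
\end{equation}
A family in $C_c^\infty(F)$ is \emph{bounded} if its supports lie in one compact set and its derivatives of each order are uniformly bounded.

Let $\mu$ be an ergodic probability measure on a compact invariant set $\Omega\subset Y_0$, and let $\E$ denote integration against $\mu$. A function of $(y,g)\in\Omega\times F$ is \emph{stationary} if it has the form $\varphi(y\cdot g)$, in which case we identify it with $\varphi$. In this way $T_r^\chi$ acts on $L^p(\mu)$, and
\begin{equation}\label{eq:mean}
T_r^\chi\varphi\to\Big(\int\chi\Big)\E\varphi\quad\text{in $L^2(\mu)$ as $r\to\infty$.}
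\end{equation}
Indeed, this is immediate for constants and for the differences $\varphi(y\cdot g)-\varphi(y)$, and these span a dense subspace.

For $y\in Y_0$, let $u_y:=(\log y)_1\colon F\to V_1$. Then $\nabla u_y$ is stationary. The \emph{drift} of an invariant probability measure is $A=(A_1,\dots,A_d):=\E\nabla u_y(e)\in V_1^d$. We say that $A$ is \emph{spanning} if the $A_a$ span $V_1$.

\begin{lemma}\label{lem:spanning}
If $\Omega$ consists of coarse quotients and $\mu$ is ergodic, then its drift is spanning.
\end{lemma}
\begin{proof}
Suppose that a nonzero $\xi\in V_1^*$ annihilates each $A_a$. The functions $w_r=r^{-1}\xi\circ u_y\circ\delta_r$ are uniformly Lipschitz and vanish at $e$. By \eqref{eq:mean} and a diagonal argument, there are $r_k\to\infty$ such that, for almost every $y$, $\nabla w_{r_k}\to0$ as distributions. Hence $w_{r_k}\to0$ uniformly on $B_1$. But $y$ is a coarse quotient, so $\sup_{B_1}|w_r|$ is bounded away from zero for large $r$.
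\end{proof}

We will often compare a smooth map $f\colon F\to H$ with a homomorphism $\phi$. Write $f=h\,\phi\exp(v)$, where $h\in H$ and $v\colon F\to\fh$, and let $\eta_a=f^{-1}X_af-\phi(X_a)$. The formula for the derivative of $\exp$ gives $\eta_a=\frac{1-e^{-\ad v}}{\ad v}(X_av+[\phi(X_a),v])$. Inverting,
\begin{equation}\label{eq:compare}
X_av+[\phi(X_a),v]=\eta_a+\tfrac12[v,\eta_a]+\tfrac1{12}[v,[v,\eta_a]]+\cdots,
\end{equation}
where the right side is a finite linear combination of the terms $(\ad v)^k\eta_a$.

\section{Flat forms and homomorphisms}\label{sec:flat}

Fix an ergodic measure $\mu$ as above. Let $\cA$ be the algebra of real functions on $\Omega$ that are smooth vectors for the action of $G$ on $L^p(\mu)$ for every $p<\infty$. Then $\fg$ acts on $\cA$ by derivations, and $\E X\varphi=0$. A form $\omega\in C^1(\fg;\cA)\otimes\fh$ is \emph{flat} if $\ud\omega+\frac12[\omega,\omega]=0$. Equivalently, it defines a map of differential graded algebras $\omega^*\colon C^*(\fh)\to C^*(\fg;\cA)$. The \emph{tautological form} $\omega(X)(y)=D_ey(X)$ is flat. For this form, $\omega^*$ is the universal pullback of \cite{AY}, and $\overline{\psi^*}=\E\omega^*$ for every ergodic map $\psi$ with limit measure $\mu$.

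The group $\exp(\cA\otimes\fh)$ acts on flat forms on the right by the \emph{gauge transformations}
\[
\omega^b:=e^{-\ad b}\omega+\frac{1-e^{-\ad b}}{\ad b}\,\ud b,\qquad b\in\cA\otimes\fh .
\]
For the tautological form, this amounts to replacing $y(g)$ by $\exp(-b(y))\,y(g)\exp(b(y\cdot g))$.

If $\omega$ is flat and $\alpha\in C^*(\fh)$, then the derivative of $\omega^*\alpha$ with respect to $\omega$, in the direction $\ud v+[\omega,v]$, is
\begin{equation}\label{eq:cartan}
\ud\,\omega^*(\iota_v\alpha)+\omega^*(\iota_v\ud\alpha).
\end{equation}
Indeed, both expressions obey the Leibniz rule in $\alpha$, and they agree on $\fh^*$. Applying this along the path $\omega^{tb}$, we see that $\E\omega^*$ and $\E(\omega^b)^*$ induce the same map on cohomology.

We say that $\omega$ is \emph{constant modulo} an ideal $\fn$ if its projection to $\fh/\fn$ has constant coefficients. The goal of this section is the following proposition.

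\begin{prop}\label{prop:split}
Let $\omega$ be a flat form which is constant modulo an ideal $\fk$. Then there is a homomorphism $\Phi\colon\fg\to\fh/[\fk,[\fk,\fk]]$ that equals $\E\omega$ modulo $[\fk,\fk]$. Furthermore, $\Phi^*$ and $\E\omega^*$ induce the same map on $H^*(\fh/[\fk,\fk])$.
\end{prop}

We need a version of Blanc's vanishing theorem \cite{Blanc} with unipotent coefficients.

\begin{lemma}\label{lem:vanishing}
Let $U$ be a unitary representation of $G$ without nonzero fixed vectors, let $U^\infty$ be its smooth vectors, and let $V$ be a finite-dimensional module on which $\fg$ acts nilpotently. Then every cocycle $\eta\in C^1(\fg;U^\infty\otimes V)$ is a norm limit of coboundaries $\ud v_n$ with $v_n\in U^\infty\otimes V$.
\end{lemma}
\begin{proof}
Choose a basis $Z_1,Z_2,\dots$ of $\fg$ such that $[\fg,Z_i]$ lies in the span of $Z_1,\dots,Z_{i-1}$. Let $U_i$ be the subrepresentation fixed by the flows of $Z_1,\dots,Z_i$. Since $U$ is the sum of the subrepresentations $U_{i-1}\ominus U_i$, we may assume that it is one of them. Then $Z=Z_i$ acts on $U$ as an injective skew-adjoint operator that commutes with $G$. Its spectral projections $1_{\{|Z|\ge\eps\}}$ commute with $G$ and converge strongly to the identity, so we may also assume that this operator has a bounded inverse.

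The Lie derivative $L_Z=\ud\iota_Z+\iota_Z\ud$ is the sum of this operator and a commuting nilpotent operator on $\wedge^*\fg^*\otimes V$. It is therefore invertible on $C^*(\fg;U^\infty\otimes V)$, and $\eta=\ud(L_Z^{-1}\iota_Z\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
We may assume that $[\fk,[\fk,\fk]]=0$. Let $W=[\fk,\fk]$, $\phi=\E\omega$, and $\eta=\omega-\phi$, so that $\eta$ has mean zero and values in $\fk$. Averaging the flatness equation gives
\begin{equation}\label{eq:curvature}
\ud\phi+\tfrac12[\phi,\phi]=-\tfrac12\E[\eta,\eta]\in C^2(\fg)\otimes W.
\end{equation}
Since $\fk$ acts trivially on $V=\fk/W$ and on $W$, the map $\ad\circ\,\phi$ makes both into $\fg$--modules, and the bracket $V\times V\to W$ is equivariant. Let $\ud_\phi=\ud+[\phi,\cdot]$ be the differential for these modules.

Modulo $W$, flatness says that $\ud_\phi\eta=0$. We apply Lemma~\ref{lem:vanishing} to the mean-zero functions in $L^2(\mu)$ and take real parts. This gives $\eta=\lim\ud_\phi v_n$ modulo $W$, so
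\[
\E[\eta,\eta]=\lim\E[\ud_\phi v_n,\eta]=\lim\ud_\phi\E[v_n,\eta].
\]
As $C^2(\fg;W)$ is finite-dimensional, $\frac12\E[\eta,\eta]=\ud_\phi\zeta$ for some $\zeta\in C^1(\fg;W)$. By \eqref{eq:curvature} and the identity $[\zeta,\zeta]=0$, the map $\Phi=\phi+\zeta$ is a homomorphism.

For the last statement, we may assume that $W=0$. Then each $\omega_t=\phi+t\eta$ is flat, and $\eta$ is the $L^2$ limit of $\ud v_n+[\omega_t,v_n]$. If $\alpha$ is closed, then \eqref{eq:cartan} gives
\[
\frac{\ud}{\ud t}\E\omega_t^*\alpha=\lim\ud\,\E\omega_t^*(\iota_{v_n}\alpha),
\]
which is exact. Hence $\E\omega^*\alpha$ is cohomologous to $\phi^*\alpha$.
\end{proof}

The next lemma lets us combine information from different quotients of $\fh$.

\begin{lemma}\label{lem:intersection}
If a gauge class contains a form that is constant modulo $\fn_1$ and a form that is constant modulo $\fn_2$, then it contains one that is constant modulo $\fn_1\cap\fn_2$.
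\end{lemma}
\begin{proof}
Call the two forms $\omega$ and $\omega^b$, and let $\fn=\fn_1+\fn_2$. We are free to multiply $\exp b$ on the right by a constant. Suppose that $b$ takes values in $\fn+\gamma_j\fh$. Modulo $\fn+\gamma_{j+1}\fh$, the form $\ud b=\omega^b-\omega$ is constant and has mean zero. It thus vanishes, so $b$ is constant modulo this ideal by ergodicity, and we can cancel the constant. By induction, we may assume that $b=b'+b''$ with $b'\in\cA\otimes\fn_1$ and $b''\in\cA\otimes\fn_2$. Then $\omega^{b'}$ equals $\omega$ modulo $\fn_1$ and $\omega^b$ modulo $\fn_2$.
\end{proof}

\section{The linearized contact equations}\label{sec:linear}

For $A\in V_1^d$ and a smooth map $v\colon F\to V_j\oplus\dots\oplus V_s$, let
\[
(S^Av)_{a,i}:=X_av_i+[A_a,v_{i-1}]_0,\qquad 1\le a\le d,\quad j<i\le s.
\]
In this section, we show that if $j<m(\fh)$, then $S^Av$ determines $v_j$ up to a polynomial. Once an integer $N$ is fixed, we call $\sigma\in C^\infty_c(F)$ \emph{admissible} if it is orthogonal to all polynomials of degree less than $N$.

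\begin{prop}\label{prop:linear}
Let $j<m(\fh)$ and let $A$ be spanning. There are an $N\ge2$ and a compact neighborhood $\mathcal N$ of $A$ with the following property. For every admissible $\sigma$ and every $A'\in\mathcal N$, there are $\chi_{a,i}\in C_c^\infty(F;\Hom(V_i,V_j))$ of integral zero such that
\begin{equation}\label{eq:linear}
T_r^\sigma v_j=\sum_{a,i}r^{j+1-i}\,T_r^{\chi_{a,i}}(S^{A'}v)_{a,i}
\end{equation}
for all $v$ and all $r>0$. If $\sigma$ ranges over a bounded family and $A'$ over $\mathcal N$, then the $\chi_{a,i}$ range over a bounded family.
\end{prop}

Let $\mathcal U$ be the enveloping algebra of $\ff$. We view $\mathcal E=\mathcal U\otimes(V_j\oplus\dots\oplus V_s)^*$ as the module of scalar left-invariant differential operators applied to $v$, graded so that $\mathcal U_k\otimes V_i^*$ has degree $k+j-i$. The components of $S^A$ are homogeneous elements of $\mathcal E$. Let $\mathcal M$ be the quotient by the submodule that they generate. The following is a version of the finite-type criterion of Tanaka \cite{Tanaka}, Doubrov--Radko \cite{DR}, and Ottazzi--Warhurst \cite{OW}.

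\begin{lemma}\label{lem:finite}
If $j<m(\fh)$ and $A$ is spanning, then $\mathcal M$ is finite-dimensional.
\end{lemma}
\begin{proof}
We extend scalars to $\C$. The quotient $\mathcal M/[\ff,\ff]\mathcal M$ is a finitely generated module over $\C[\xi_1,\dots,\xi_d]$. Its fiber at $\xi\in\C^d$ is dual to the space of solutions of
\[
\xi_av_i+[A_a,v_{i-1}]_0=0,\qquad 1\le a\le d,\quad j<i\le s.
\]
Suppose that there is a nonzero solution with $\xi\ne0$. Then $v_j\neq0$. Since the $A_a$ generate $\gr\fh$, the $v_i$ span an ideal. The centralizer of this ideal is an ideal, and it contains $\sum c_aA_a$ whenever $\sum c_a\xi_a=0$. The quotient by the centralizer is thus generated by one element, so $\ad v_j$ has rank at most one. This contradicts $j<m(\fh)$. Therefore $\mathcal M/[\ff,\ff]\mathcal M$ is supported at the origin, and it is finite-dimensional.

We claim that, for any finite-dimensional positively graded Lie algebra $\ff$, a finitely generated graded module with this last property is finite-dimensional. We induct on $\dim[\ff,\ff]$, the abelian case being trivial. Choose a nonzero homogeneous $Z\in[\ff,\ff]$ that is central in $\ff$. By induction, $\mathcal M/Z\mathcal M$ is finite-dimensional, so $\mathcal M$ is finitely generated over $\C[Z]$ by the graded Nakayama lemma. On the finite-dimensional $\C(Z)$--vector space $\mathcal M\otimes_{\C[Z]}\C(Z)$, the nonzero scalar $Z$ is a sum of commutators. Taking traces, we find that this space is zero. Hence $\mathcal M$ is a finitely generated torsion $\C[Z]$--module, as desired.
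\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
First, if $\chi\in C_c^\infty(F)$, then
\begin{equation}\label{eq:div}
\int\chi=0\quad\Longrightarrow\quad\chi=\sum_aX_a\chi_a\quad\text{for some }\chi_a\in C_c^\infty(F).
\end{equation}
To see this, integrate in one exponential coordinate at a time to write $\chi$ as the divergence of a compactly supported field. Then expand that field in a left-invariant frame, whose elements are divergence-free and are sums of words in the $X_a$. This construction preserves bounded families.

The space $\mathcal U_k$ is dual to the homogeneous polynomials of degree $k$ \cite[Chapter 1]{FS}. Suppose that $\sigma=\sum_PP^t\chi_P$, where $P$ runs over a basis of $\mathcal U_k$ and $P^t$ is its transpose. If $\sigma$ is admissible and $k<N$, then testing against the dual basis shows that each $\chi_P$ has integral zero. By \eqref{eq:div} and induction, $\sigma$ has such an expression with $k=N$.

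By Lemma~\ref{lem:finite}, we can choose $N\geq 2$ with $\mathcal M_N=0$. Then every element of $\mathcal E_N$ has the form $\sum P_{a,i}(S^Av)_{a,i}$, where $P_{a,i}$ is a matrix of operators of degree $N+i-j-1$. This is the surjectivity of a linear map between finite-dimensional spaces, so it persists for $A'$ near $A$, with a continuous choice of right inverse. We apply it to each $Pv_j$ in $\int\sigma v_j=\sum\int\chi_PPv_j$ and integrate by parts. This gives \eqref{eq:linear} for $r=1$ at the identity, with kernels that are sums of derivatives. The general case follows on replacing $v_i(x)$ by $r^{j-i}v_i(g\delta_rx)$.
\end{proof}

\section{Extremal maps}\label{sec:extremal}

For $u\colon F\to V_1$, we measure the distance from $u$ to the affine maps by
\[
\beta_u(g,r):=\frac1r\min_{\ell\text{ affine}}\Big(\fint_{B(g,r)}|u-\ell|^2\Big)^{1/2}.
\]

\begin{prop}\label{prop:extremal}
Suppose that $m(\fh)\ge2$ and that $\Omega\subset Y_0$ is a nonempty compact invariant set of coarse quotients. Then there are a nonempty compact invariant set $\Omega'\subset\Omega$ and a $C>0$ such that
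\begin{equation}\label{eq:decay}
\beta_{u_y}(g,r)\le Cr^{-2/3}\qquad\text{for all }y\in\Omega',\ g\in F,\ r\ge1.
\end{equation}
\end{prop}

The drifts of the invariant probability measures on $\Omega$ form a compact convex set. Let $A$ be a point of this set of maximal Euclidean norm. Since $A$ is extreme, the measures with drift $A$ form a closed face, which contains an ergodic measure, as in \cite{MST}. By Lemma~\ref{lem:spanning}, $A$ is spanning. By the pointwise ergodic theorem \cite{Lindenstrauss} for the balls of $F$, we can fix $y\in\Omega$ with $\fint_{B_R}\nabla u_y\to A$. By continuity, it suffices to prove \eqref{eq:decay} for this $y$ and to let $\Omega'$ be its orbit closure.

Maximality will let us bound the quadratic quantity $|\nabla u-A|^2$ by a linear one. This use of a maximal derivative is familiar from differentiability theory \cite{Preiss}.

\subsection{Smoothing}

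\begin{lemma}\label{lem:smooth}
For every $\eps_0\in(0,1]$, there is a smooth $f\colon F\to H$ with bounded derivatives $f^{-1}X_af$ such that $u=(\log f)_1$ satisfies
\[
\sup|u-u_y|<\infty,\qquad|\nabla u|^2\le|A|^2+\eps_0,\qquad\fint_{B_R}\nabla u\to A.
\]
\end{lemma}
\begin{proof}
For $\tau>0$ small, $R$ large, and $p\in F$, let $u^p(g)=\fint_{B_{\tau R}}u_y(pzp^{-1}g)\,\ud z$. Suppose that $g=ph$ with $h\in B_{2R}$. By homogeneity, $|h^{-1}zh|\le c(\tau)R$ for $z\in B_{\tau R}$, where $c(\tau)\to0$ as $\tau\to0$. Hence $|u^p(g)-u_y(g)|\le Cc(\tau)R$.

The gradient $\nabla u^p(g)$ is the average of $\nabla u_y$ over $pB_{\tau R}h$. For fixed $x\in F$ we have $|hxh^{-1}|=o(R)$, so these sets are right F\o lner as $R\to\infty$, uniformly in $p$ and $h$. Every weak limit of the corresponding measures on $\Omega$ is therefore invariant. By maximality, $|\nabla u^p(g)|\le|A|+o(1)$ uniformly.

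Take a smooth partition of unity $(\varphi_p)$ subordinate to the balls $B(p,2R)$ about a maximal $R$--separated set, with $\sum|\nabla\varphi_p|\le C/R$. Let $u=\sum\varphi_pu^p$. Then $u-u_y$ is bounded and
\[
|\nabla u|=\Big|\sum\varphi_p\nabla u^p+\sum(u^p-u_y)\nabla\varphi_p\Big|\le|A|+o(1)+Cc(\tau).
\]
We choose $\tau$, then $R$, and set $f=y\exp(u-u_y)$. Since $u-u_y$ and its gradient are bounded, the derivatives $f^{-1}X_af$ are bounded, and the averages of $\nabla(u-u_y)$ over large balls tend to zero.
\end{proof}

For the rest of this section, $f$ and $u$ are as in Lemma~\ref{lem:smooth}, $\beta=\beta_u$, and $M\ge1$ is a bound for the $f^{-1}X_af$. The value of $\eps_0$ will be chosen last. Until then, \emph{constants do not depend on $\eps_0$ or $M$}. Let
\[
\nu:=2\langle A,A-\nabla u\rangle+2\eps_0\ge|\nabla u-A|^2+\eps_0,\qquad
\nu^*(g,r):=\sup_{r'\ge r}\fint_{B(g,r')}\nu .
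\]
Then $\nu^*(e,R)\le3\eps_0$ for large $R$, and $\beta\le C\sqrt{\nu^*}$ by the Poincar\'e inequality.

\subsection{Decay estimates}
We take $N$ and $\mathcal N$ from Proposition~\ref{prop:linear} with $j=1$.

\begin{lemma}\label{lem:nonlinear}
There is an $\eps_1>0$ with the following property. For each bounded family of admissible $\sigma$, there are $K,C\ge1$ such that if $\nu^*(g,r)\le\eps_1$ and $r\ge M$, then
\[
r^{-1}|T_r^\sigma u(g)|\le C\Big(\beta(g,Kr)\sqrt{\nu^*(g,r)}+\frac Mr\Big).
\]
\end{lemma}
\begin{proof}
Choose $K$ so that $B_K$ contains the supports of all the kernels in \eqref{eq:linear}. Let $A'$ be the gradient of the best affine approximation of $u$ on $B(g,Kr)$. The Poincar\'e inequality gives $|A'-A|\le C\sqrt{\nu^*(g,r)}$ with $C$ independent of $K$, so $A'\in\mathcal N$ if $\eps_1$ is small.

Let $\phi\colon F\to H$ be the homomorphism with $\phi(X_a)=A'_a$. Write $f(gx)=h\phi(x)\exp v(x)$ and let $w_i(x)=r^{-i}v_i(\delta_rx)$. Replacing $h$ by $h\exp Y$, with $Y\in V_i$, subtracts $Y$ from $v_i$ and does not affect the lower layers. We can thus assume that $w$ has mean zero on $B_K$. Taking norms on $B_K$, we have
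\[
\|w_1\|_2\le C\beta(g,Kr),\qquad\|\nabla w_1\|_2\le C\sqrt{\nu^*(g,r)},\qquad\|\nabla w_1\|_\infty\le C.
\]

For $i\ge2$, multiply the $i$th component of \eqref{eq:compare} by $r^{1-i}$. Each term that involves a higher component of $\eta_a$, or the difference between $[\cdot,\cdot]$ and $[\cdot,\cdot]_0$, acquires a factor of at most $CM/r$. Hence, with $w_{<i}=(w_1,\dots,w_{i-1})$,
\[
|(S^{A'}w)_{a,i}|\le C(1+|w_{<i}|)^s\big(|w_{<i}|\,|\nabla w_1|+M/r\big).
\]
By induction on $i$, we get $\|w\|_\infty\le C$. A second induction, using the Poincar\'e inequality, gives $\|w\|_2\le C(\|w_1\|_2+M/r)$. Therefore
\[
\|S^{A'}w\|_1\le C\big(\|w_1\|_2\|\nabla w_1\|_2+M/r\big).
\]
Since $r^{-1}T_r^\sigma u(g)=\int\sigma w_1$, the lemma follows from \eqref{eq:linear}.
\end{proof}

We equip the space of balls $F\times(0,\infty)$ with the metric of Bonk and Schramm \cite{BS},
\[
\rho\big((g,r),(g',r')\big)=2\log\frac{d(g,g')+\max(r,r')}{\sqrt{rr'}}.
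\]
Let $R_1=M/\eps_0$. Given $\eps>0$, we call $(g,r)$ \emph{bad} if $\nu^*(g,r)\ge\eps$ or $r\le R_1$, and we let $D$ be the $\rho$--distance to the set of bad balls. The next lemma is a Campanato-type iteration.

\begin{lemma}\label{lem:decay}
There are $\eps\in(0,\eps_1]$ and $C>0$ such that $\beta\le C\sqrt{\nu^*}\,e^{-2D/3}$.
\end{lemma}
\begin{proof}
Fix a smooth probability density $\chi$ that is supported in $B_1$, positive on $\overline{B}_{1/2}$, and invariant under inversion. Then $T_r^\chi$ fixes affine maps. Let $\Pi_{g,r}$ be the orthogonal projection onto the polynomials of degree less than $N$, for the weight $\chi(\delta_{1/r}(g^{-1}\,\cdot\,))$.

Suppose that $(g,r)$ is not bad. Let $\theta\le1/4$ and $P=\Pi_{g,r/\theta}u$. On $B(g,r/\theta)$, the polynomial $P$ is within $C\theta^{-1}r\beta(g,r/\theta)$ of an affine map. If $\ell$ is the affine part of its Taylor expansion at $g$, it follows that
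\[
|P-\ell|\le C\theta r\beta(g,r/\theta)\qquad\text{on }B(g,2r).
\]
For $h\in B(g,r)$, we have $T^\chi_{\theta r}(u-P)(h)=T_r^\sigma u(g)$, where $\sigma$ lies in a bounded admissible family depending only on $\theta$. So Lemma~\ref{lem:nonlinear} applies to this quantity. Finally, the mean square of $u-T^\chi_{\theta r}u$ on $B(h,\theta r)$ is at most $C(\theta r)^2\beta(h,2\theta r)^2$, and we can average this bound over $h\in B(g,2r)$. We apply these three estimates to the terms of
\[
u-\ell=T^\chi_{\theta r}(P-\ell)+T^\chi_{\theta r}(u-P)+(u-T^\chi_{\theta r}u)
\]
and obtain
\begin{multline}\label{eq:campanato}
\beta(g,r)\le C\theta\beta(g,r/\theta)+C_\theta\Big(\sqrt\eps\,\beta(g,K_\theta r)+\frac Mr\Big)\\
+C\theta\Big(\fint_{B(g,2r)}\beta(h,2\theta r)^2\,\ud h\Big)^{1/2},
\end{multline}
where $C$ is independent of $\theta$.

Up to a constant factor, $\nu^*(h,2\theta r)$ is bounded by $\nu^*(g,r)$ plus the sum of the averages of $\nu$ over the balls $B(h,2^{-k}r)$ with $2\theta\le2^{-k}\le1$. Hence
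\[
\fint_{B(g,2r)}\nu^*(h,2\theta r)\,\ud h\le C\log(1/\theta)\,\nu^*(g,r).
\]
Also, since $\nu^*\ge\eps_0$ and $(g,R_1)$ is bad,
\begin{equation}\label{eq:floor}
M/r\le\nu^*(g,r)\,e^{-D(g,r)}.
\end{equation}

For $t>0$, let $\lambda=\beta\,e^{2\min(D,t)/3}/\sqrt{\nu^*}$. This function is bounded, and it is at most $C$ on bad balls. The balls $(g,r/\theta)$ and $(h,2\theta r)$ are within distance $\log(5/\theta)$ of $(g,r)$, and $\nu^*$ is nonincreasing in $r$. So if $(g,r)$ is not bad, \eqref{eq:campanato} gives
\[
\lambda(g,r)\le\Big(C\theta^{1/3}\sqrt{\log(1/\theta)}+C_\theta K_\theta^{2/3}\sqrt\eps\Big)\sup\lambda+C_\theta\sqrt\eps.
\]
We choose $\theta$, and then $\eps$, so that the coefficient of $\sup\lambda$ is at most $1/2$. Then $\sup\lambda$ is bounded independently of $t$, and we let $t\to\infty$.
\end{proof}

\subsection{Excluding bad balls}
To finish, we descend from a huge ball, on which $\nu^*$ is tiny, to an almost nearest bad ball. Lemma~\ref{lem:decay} will show that $\nu^*$ grows by only a bounded factor on the way.

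\begin{proof}[Proof of Proposition~\ref{prop:extremal}]
We claim that if $\eps_0$ is small enough, then no bad ball has radius greater than $e^3R_1$. Suppose that $x$ is such a ball, of radius $r_x$. Choose $z=(e,R)$ with $R$ so large that $\nu^*(z)\le3\eps_0$ and $\rho(z,x)\le\log(R/r_x)+1$. Let $(g_0,r_0)$ be a bad ball at distance at most $D(z)+1$ from $z$. This distance is less than $\log(R/R_1)$, so $r_0>R_1$, and therefore $\nu^*(g_0,r_0)\ge\eps$.

Let $R'=|g_0|+\max(R,r_0)$, $r_k=2^kr_0$, and $\nu_k=\nu^*(g_0,r_k)$. Let $n\ge0$ be the least index with $r_n\ge R'$. Then $\nu_n\le2^Q\nu^*(z)\le C\eps_0$. For $k\le n$,
\[
\rho(z,(g_0,r_k))\le2\log\frac{3R'}{\sqrt{Rr_k}}=\rho(z,(g_0,r_0))+2\log3-k\log2,
\]
so the triangle inequality gives $D(g_0,r_k)\ge k\log2-4$. In particular, $(g_0,r_k)$ is not bad if $6\le k\le n$.

Let $P_k=\Pi_{g_0,r_k}\nu$ and $p_k=\sup_{B(g_0,r_k)}|P_k|$. The values of $P_k-P_{k+1}$ on $B(g_0,r_k)$ have the form
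\[
T_{r_k}^\sigma\nu(g_0)=2r_k^{-1}\sum_a\big\langle A_a,T_{r_k}^{X_a\sigma}u(g_0)\big\rangle,
\]
with $\sigma$ in a fixed bounded admissible family. By Lemma~\ref{lem:nonlinear}, Lemma~\ref{lem:decay}, and \eqref{eq:floor},
\[
p_k\le p_{k+1}+C2^{-2k/3}\nu_k\qquad(6\le k<n),
\]
while $p_n\le C\nu_n$. Since $\nu\ge0$, its average over $B(g_0,r_l/2)$ is at most $CT_{r_l}^\chi\nu(g_0)=CT_{r_l}^\chi P_l(g_0)\le Cp_l$. Therefore, for $6\le k<n$,
\[
\nu_k\le C\nu_n+C\max_{k<l\le n}p_l\le C\nu_n+C\sum_{k<l<n}2^{-2l/3}\nu_l.
\]
The discrete Gronwall inequality gives $\nu_6\le C\nu_n$, and this also holds trivially if $n\le6$. Thus $\eps\le\nu_0\le2^{6Q}\nu_6\le C\eps_0$. We fix $\eps_0<\eps/C$, which proves the claim.

By the claim, $D(g,r)\ge\log(r/R_1)-3$ for all $(g,r)$. Since $\nu$ is bounded, Lemma~\ref{lem:decay} gives $\beta(g,r)\le C(R_1/r)^{2/3}$. As $u-u_y$ is bounded, \eqref{eq:decay} follows.
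\end{proof}

\section{Straightening the lower layers}\label{sec:layers}

We now improve the growth estimate \eqref{eq:decay} to an exact statement.

\begin{prop}\label{prop:layers}
Let $\mu$ be an ergodic measure with spanning drift $A$ on a compact invariant set satisfying \eqref{eq:decay}. Then the tautological form is gauge equivalent to a form that is constant modulo $\gamma_{m(\fh)}\fh$.
\end{prop}

We will use a standard singular integral estimate. If $\chi\in C_c^\infty(F)$ has integral zero and $1<p<\infty$, then
\begin{equation}\label{eq:cz}
\sup_n\Big\|\sum_{k=0}^nT^\chi_{2^k}\Big\|_{L^p(\mu)\to L^p(\mu)}<\infty.
\end{equation}
The corresponding bound on $L^p(F)$ is part of Calder\'on--Zygmund theory on homogeneous groups (see \cite[Chapter 6]{FS} and \cite[Chapter XIII, \S5]{Stein}). It passes to $L^p(\mu)$ by the transference principle for amenable groups \cite{CW}.

\begin{proof}[Proof of Proposition~\ref{prop:layers}]
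We induct on $j<m(\fh)$. Suppose that $\omega$ lies in the given gauge class and is constant modulo $\gamma_j\fh$. When $j=1$, we take $\omega$ to be the tautological form. We will make $\omega$ constant modulo $\gamma_{j+1}\fh$.

Pull $\omega$ back to $\ff$. By the Sobolev embedding theorem, elements of $\cA$ have smooth representatives along almost every orbit. So for almost every $y$, there is a smooth $f_y\colon F\to H$ with $f_y(e)=e$ and $f_y^{-1}Xf_y(g)=\omega(X)(y\cdot g)$. Let $\phi\colon F\to H$ be the homomorphism with $\phi(X_a)=\E\omega(X_a)$, and write $f_y=\phi\exp(v)$. Gauge transformations preserve the mean of the first layer, so $\phi(X_a)_1=A_a$.

Equation \eqref{eq:compare} holds with $\eta_a=\omega(X_a)-\phi(X_a)$, which is stationary and has mean zero. Both $v$ and $\eta_a$ take values in $\gamma_j\fh$. In particular, $X_av_j=\eta_{a,j}$, so $v_j(gx)-v_j(g)$ is stationary in $g$ for each $x$. Below, $O(t)$ denotes a quantity whose $L^p(\mu)$ norm is at most $C_pt$ for every $p<\infty$. By H\"older's inequality, such bounds can be multiplied.

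\emph{Step 1: the higher layers.} Suppose that $\tau\in(0,1]$ and that $v_j=O(r^\tau)$ on $B_r$ for all $r\ge1$. We claim that, for $i>j$,
\begin{equation}\label{eq:growth}
X_av_i=O(r^{i-j-1+\tau})\quad\text{and}\quad v_i=O(r^{i-j+\tau})\qquad\text{on }B_r.
\end{equation}
Indeed, \eqref{eq:compare} expresses $X_av_i$ as the sum of $\eta_{a,i}$, terms linear in $v_j,\dots,v_{i-1}$, and terms multilinear in $v_{i_1},\dots,v_{i_k},\eta_a$, where $k\ge1$ and $i_1+\dots+i_k\le i-j$. By induction on $i$, a term of the last kind is $O(r^{i-j-k(j-\tau)})$. This gives the first bound, and integration along geodesics gives the second. The same count shows that, on $B_r$,
\begin{multline}\label{eq:source}
r^{j+1-i}(S^Av)_{a,i}=r^{j+1-i}\big(\eta_{a,i}+\tfrac12[v_{i-1},\eta_{a,1}]_0\big)\\
+O\big(r^{\tau-1}+r^{1-2(j-\tau)}\big).
\end{multline}
The bracket term vanishes if $j\ge2$.

\emph{Step 2: a preliminary bound.} For every admissible $\sigma$, the stationary function $T_r^\sigma v_j$ is $O(r^{1/3})$ for $r\ge1$. If $j=1$, this follows from \eqref{eq:decay}, because $v_1-u_y$ is affine. If $j\ge2$, then Step 1 applies with $\tau=1$, and \eqref{eq:linear} and \eqref{eq:source} even give $O(1)$.

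Choose $\kappa\in C_c^\infty(F)$ of integral one that is orthogonal to the homogeneous polynomials of degrees $1,\dots,N-1$. Let
\[
w_{-1}=v_j,\qquad w_k=T_{2^k}^\kappa v_j\quad(k\ge0),\qquad c_k=w_k-w_{k+1},\qquad b_k=v_j-w_k.
\]
The functions $c_k$, $b_k$, and $X_aw_k$ are stationary. We have $c_{-1}=O(1)$, and $c_k=T^\sigma_{2^k}v_j$ for $k\ge0$, where $\sigma=\kappa-2^{-Q}\kappa\circ\delta_{1/2}$. Both $\sigma$ and $\tilde X_a\sigma$ are admissible, so $c_k=O(2^{k/3})$ and $X_ac_k=O(2^{-2k/3})$.

By \eqref{eq:parts} and \eqref{eq:div}, $X_aw_k$ is a sum of terms $T_{2^k}^\chi\eta_{a',j}$ with fixed kernels $\chi$. It thus tends to zero in $L^2(\mu)$ by \eqref{eq:mean}. Summing geometric series, we find
\begin{equation}\label{eq:pieces}
b_k=O(2^{k/3}),\qquad X_aw_k=\sum_{l\ge k}X_ac_l=O(2^{-2k/3}).
\end{equation}
Since
\begin{equation}\label{eq:cocycle}
v_j(g)=b_k(y\cdot g)-b_k(y)+w_k(g)-w_k(e),
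\end{equation}
taking $2^k$ comparable to $r$ shows that Step 1 applies with $\tau=1/3$.

\emph{Step 3: the main term.} We claim that there are stationary functions $\Theta_a=O(1)$ such that, for $r=2^k\ge1$,
\begin{equation}\label{eq:main}
c_k=\sum_aT_r^{\chi_{a,j+1}}\Theta_a+O(r^{-1/3}).
\end{equation}
By stationarity, it suffices to check this at $e$, so we work on a ball of radius comparable to $r$. We insert \eqref{eq:source} into \eqref{eq:linear}. The error term, and the terms $\eta_{a,i}$ with $i\ge j+2$, contribute $O(r^{-1/3})$. If $j\ge2$, this proves the claim with $\Theta_a=\eta_{a,j+1}$.

Suppose that $j=1$, so that $\eta_{a,1}=X_av_1$. For $i\ge3$, write
\[
[v_{i-1},X_av_1]_0=X_a[v_{i-1},v_1]_0-[X_av_{i-1},v_1]_0.
\]
By \eqref{eq:parts} and \eqref{eq:growth}, applying $r^{2-i}T_r^{\chi_{a,i}}$ to either term gives $O(r^{-1/3})$. For $i=2$, telescoping gives
\begin{multline*}
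[v_1,X_av_1]_0=\sum_{l=-1}^{k-1}[c_l,X_aw_l+X_aw_{l+1}]_0\\
+[w_k,X_aw_k]_0+X_a\sum_{l=-1}^{k-1}[w_{l+1},c_l]_0.
\end{multline*}
On our ball, $w_l=v_1-b_l=O(r^{1/3})$ for $l\le k$. By \eqref{eq:pieces} and \eqref{eq:parts}, the last two terms therefore contribute $O(r^{-1/3})$. In the first sum, the $l$th term is stationary and is $O(2^{-l/3})$. So \eqref{eq:main} holds with
\[
\Theta_a=\eta_{a,2}+\frac12\sum_{l=-1}^\infty[c_l,X_aw_l+X_aw_{l+1}]_0.
\]

\emph{Step 4: the gauge transformation.} By \eqref{eq:cz} and \eqref{eq:main}, the functions $b_k=\sum_{l<k}c_l$ are bounded in each $L^p(\mu)$, $p<\infty$. Let $b$ be a weak subsequential limit in $L^2(\mu)$. It lies in each of these spaces, and \eqref{eq:pieces} and \eqref{eq:cocycle} give $v_j(g)=b(y\cdot g)-b(y)$. The left side is a primitive of $(\omega-\phi)_j$, so it is a smooth function of $g$ with values in each $L^p(\mu)$. Hence $b\in\cA\otimes V_j$ and $\ud b=(\omega-\phi)_j$. Modulo $\gamma_{j+1}\fh$, we obtain $\omega^{-b}=\omega-\ud b=\phi$, as desired.
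\end{proof}

\section{Quasi-isometries and isomorphisms}\label{sec:proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Since $\fh$ is finite-dimensional, finitely many ideals $\fn_1,\dots,\fn_l$ suffice in \eqref{eq:core}, and we may discard those with $m(\fh/\fn_i)=1$. Composition with $H\to H/\exp\fn_i$ is a continuous equivariant map of the spaces $Y_0$, and it preserves coarse quotients. Starting from the orbit closure of $f$, we apply Proposition~\ref{prop:extremal} to these quotients in turn, each time passing to the preimage of $\Omega'$. This leaves a nonempty compact invariant set on which \eqref{eq:decay} holds for all $l$ quotients.

Let $\mu$ be an ergodic measure on this set, let $\psi$ be an ergodic map in the set with limit measure $\mu$, and let $\omega$ be the tautological form. By Lemma~\ref{lem:spanning} and Proposition~\ref{prop:layers}, for each $i$ some gauge transform of $\omega$ is constant modulo $\fn_i+\gamma_{m(\fh/\fn_i)}\fh$. Here we lift gauge transformations by a linear section of $\fh\to\fh/\fn_i$. By Lemma~\ref{lem:intersection}, some $\omega^b$ is constant modulo $\fk$.

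Let $\Phi$ be the homomorphism that Proposition~\ref{prop:split} associates to $\omega^b$. Modulo $[\fh,\fh]$, we have $\Phi=\E\omega^b=\E\omega$, which is surjective because the drift is spanning. Since $\fh$ is nilpotent, $\Phi$ is surjective. Finally, on $H^*(\fh/[\fk,\fk])$ we have $\Phi^*=\E(\omega^b)^*=\E\omega^*=\overline{\psi^*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
By Pansu's theorem, $\gr\fg\cong\gr\fh$, so $\dim\fg=\dim\fh$ and $m(\fg)=m$. We apply Theorem~\ref{thm:maps} to a quasi-isometry in $Y_0$. If $[\fk,[\fk,\fk]]=0$, then $\Phi$ is a surjection between algebras of equal dimension, which proves (2). In general, $\fk\subset\gamma_m\fh$, so $\Phi$ induces a surjection between the quotients in (1). By symmetry there is a surjection in the other direction, so both are isomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We check that the core has step at most two. In case (1), $\fk\subset[\fh,\fh]$.

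In case (2), we may assume that $n\ge4$. The elements of degree $j$ whose adjoint has rank at most one form a closed cone, invariant under conjugation by diagonal matrices. If this cone is nonzero, it therefore contains an elementary matrix $E_{i,i+j}$. The adjoint of that matrix has rank $n-1-j$. Hence $m\ge n-2$, and $\fk$ is abelian.

In case (3), recall that commuting elements of a free Lie algebra are proportional. Let $Y\neq0$ have degree $j<k$. If $j\ge2$, then $\ad Y$ is injective on the first layer. If $j=1$ and $X$ is an independent element of degree one, then $[Y,X]$ and $[Y,[Y,X]]$ are independent. Hence $m\ge k$.

For (4), the core of a product is contained in the product of the cores.
\end{proof}

Finally, we consider the algebras in \eqref{eq:example}. Both have associated graded algebra $\fh_0$, with $e_1,\dots,e_6$ in degrees $1,1,2,3,4,5$. Let $Y=ae_1+be_2$ be a nonzero element of $\fh_0\otimes\C$. Its brackets with $e_3$ and $e_4$ are independent if $a\ne0$, and its brackets with $e_1$ and $e_5$ are independent if $a=0$. So the cone is rigid, and Corollary~\ref{cor:examples}(1) applies. The quotient $\fh_t/\gamma_5\fh_t$ has an abelian ideal of codimension one when $t=0$ but not when $t=1$. Thus the two groups are not quasi-isometric.

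To compare their cohomology, give $e^1,\dots,e^6$ the weights $1,2,3,4,5,7$, which both differentials preserve. The algebra $\fh_0$ is the nilradical of a Borel subalgebra of split type $G_2$. By Kostant's theorem \cite{Kostant}, or by direct calculation, its cohomology groups in degrees $0,\dots,6$ have bases of weights
\[
\{0\},\quad\{1,2\},\quad\{5,6\},\quad\{10,12\},\quad\{16,17\},\quad\{20,21\},\quad\{22\}.
\]
These weights are distinct, so the spectral sequence of the lower central series degenerates, and $\fh_1$ has the same list. The weights force all products of classes of positive degree to vanish, except for those in degree six, which are given by Poincar\'e duality. Therefore $H^*(\fh_0)$ and $H^*(\fh_1)$ are isomorphic algebras.

\section{Ergodic maps and Massey products}\label{sec:massey}

To prove Proposition~\ref{prop:massey}, we superpose oscillations at widely separated scales, arranged so that each one cancels the large error made by the next. The construction was motivated by the multiscale fillings of Wenger and Young \cite{WY}.

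\begin{proof}[Proof of Proposition~\ref{prop:massey}]
Let $e^1,e^2,e^3$ be a basis of $\fh^*$ with $\ud e^1=\ud e^2=0$ and $\ud e^3=e^2\wedge e^1$. Up to sign, $[e^1\wedge e^3]$ is the Massey product $\langle e^1,e^1,e^2\rangle$.

Let $t_1,t_2$ be the coordinates on $\R^2$, and set $t_{n+2}=t_n$. Fix a small $\eps>0$. Choose $a_1=1$ and positive numbers $a_2,a_3,\dots$ with
\[
\sum_{n\ge2}a_n+\sum_{n\ge1}\sum_{k\ge n+2}\frac{a_k}{a_na_{n+1}}\le\eps.
\]
Let $\hat\sigma_n\colon\R\to[-1,1]$ be a smooth periodic function of mean zero that equals $1$ near $0$, such that $\{\hat\sigma_n^2\ne1\}$ has density at most $\eps2^{-n}$ in every interval $[-T,T]$. Let $q_n\ge1-\eps2^{-n}$ be the mean of $\hat\sigma_n^2$. For large numbers $L_n$ to be chosen, let $\sigma_n=\hat\sigma_n(t_n/L_n)$ and
\[
\lambda_n=(-1)^n\frac{\sigma_{n+1}\prod_{k\ge n+2}\sigma_k^2}{\prod_{k\ge n}q_k},\qquad y_n=\frac{\sigma_n\lambda_n}{a_na_{n+1}}.
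\]
The product in the numerator is locally finite if $L_n$ grows fast enough, and $|\lambda_n|\le2$. Let $x_n$ and $p_n$ be periodic functions of $t_n$ with $\ud x_n=a_n\sigma_n\,\ud t_n$ and $\ud p_n=(\sigma_n^2-q_n)\,\ud t_n$. Since $\sigma_{n+1}\sigma_{n+2}\lambda_{n+1}=-q_n\lambda_n$, we have
\begin{equation}\label{eq:cancel}
y_n\,\ud x_n+y_{n+1}\,\ud x_{n+2}=a_{n+1}^{-1}\lambda_n\,\ud p_n.
\end{equation}
Define $\alpha_1=\sum\ud x_n$, $\alpha_2=\sum\ud y_n$, and
\[
\alpha_3=y_1\,\ud x_2+\sum_{n\ge1}\Big(\sum_{k\ge n+2}y_n\,\ud x_k-\sum_{k<n}x_k\,\ud y_n-a_{n+1}^{-1}p_n\,\ud\lambda_n\Big).
\]

The functions $x_n$ and $p_n$ depend only on $L_n$, whereas $y_n$ depends on the $L_k$ with $k\ge n$, and $\lambda_n$ on those with $k>n$. We choose the $L_k$ successively, making the derivatives of $\sigma_k$ of orders $1,\dots,k$ as small as required by the earlier choices. In this way, we arrange that $\ud y_n$, $\sum_{k<n}x_k\,\ud y_n$, and $a_{n+1}^{-1}p_n\,\ud\lambda_n$ have $C^{n-1}$ norm at most $\eps2^{-n}$, and that the $\sigma_n$ and $\lambda_n$ are bounded in each $C^l$ uniformly in $n$. All the series then converge in every $C^l(\R^2)$. By \eqref{eq:cancel},
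\[
\ud\alpha_3=\sum_{n,k}\ud y_n\wedge\ud x_k=\alpha_2\wedge\alpha_1.
\]
Hence there is an $f\in Y_0(\R^2,H)$ with $f^*e^i=\alpha_i$.

The forms $\alpha_1$ and $\alpha_2$ are uniform limits of differentials of bounded functions. Their averages over large balls thus tend to zero uniformly in the center, so $\overline{\psi^*}$ vanishes on $H^1(\fh)$ for every ergodic $\psi$ in the orbit closure of $f$. On the other hand, up to a uniform error of at most $C\eps$,
\[
\alpha_1\wedge\alpha_3=\ud x_1\wedge y_1\,\ud x_2=-\prod_{k\ge1}\frac{\sigma_k^2}{q_k}\,\ud t_1\wedge\ud t_2.
\]
The product is nonnegative, and it is at least $1$ on a subset of density at least $1-\eps$ in each square $[-T,T]^2$. If $\eps$ is small, averaging over these squares gives an invariant measure on the orbit closure for which the pullback of $e^1\wedge e^3$ has nonzero mean. Some ergodic component has the same property. Let $\psi$ be an ergodic map in the orbit closure with this limit measure. The differential on $C^*(\R^2)$ is zero, so $\overline{\psi^*}[e^1\wedge e^3]\ne0$.

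The linear part of a $C_\infty$--morphism carries a triple Massey product into the Massey product of the images. Here the latter is $\langle0,0,0\rangle=\{0\}$, which proves the last statement.
\end{proof}

\end{document}
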